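\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Harmonic functions on polycyclic groups]{Harmonic functions on polycyclic groups: Finitely supported random walks with Lebesgue boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60B15, 60J50; Secondary 31C35, 42A38, 28A80}
\keywords{Polycyclic group, harmonic measure, Poisson boundary, minimal harmonic function, refinement equation, transfer operator}

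\begin{abstract}
Let $K$ be a totally real number field of unit rank $r$, and let $\Gamma$ be the $ax+b$ group formed from its integers and its totally positive units. Then $\Gamma$ is a cocompact lattice in a connected solvable Lie group. For $r\geq4$, we show that a finitely supported random walk on $\Gamma$ has harmonic measure equivalent to Lebesgue measure, with an $L^{2}$ density, whenever its drift is regular and its translation part is sufficiently spread out. Hence a finitely supported walk on a lattice in a connected Lie group need not have singular harmonic measure. The density gives a formula for almost every minimal positive harmonic function. For positive filters, the density is unbounded on every open set, and an $L^{2}$ density is impossible if $r\leq3$.
\end{abstract}
\maketitle
\tableofcontents

\section{\label{Intr}Introduction}

A finitely supported probability measure $\mu$ on a group $\Gamma$ of affine maps of a Euclidean space $E$ defines two operators. The \emph{Markov operator} acts on functions on $\Gamma$,
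\begin{equation}
(Ph)(g)=\sum_{s}\mu(s)\,h(gs),\label{eqIntr.1}
\end{equation}
and the \emph{refinement operator} acts on $L^{1}(E)$,
\begin{equation}
(Mf)(x)=\sum_{s}\mu(s)\,\left|\det s\right|^{-1}f(s^{-1}x).\label{eqIntr.2}
\end{equation}
If $f$ is a probability density with $Mf=f$, then for almost every $x\in E$ the function
\begin{equation}
h_{x}(g)=\left|\det g\right|^{-1}f(g^{-1}x)\label{eqIntr.3}
\end{equation}
solves $Ph=h$. When the maps contract on average, $M$ fixes a unique probability \emph{measure} $\nu$, the harmonic measure of the random walk. We ask whether $\nu$ can have a density if $\Gamma$ is a lattice in a connected Lie group which has $E$ as a boundary.

This is the solvable case of the \emph{singularity problem}. Furstenberg \cite{Fur71} showed that lattices in semisimple groups carry random walks whose harmonic measure is in the Lebesgue class, and Lyons and Sullivan \cite{LySu84} gave a general discretization procedure of this kind. These walks have infinite support. Kaimanovich and Le Prince \cite{KaLP11} conjectured, in the setting of $\mathrm{SL}_{n}(\R)$, that finite support forces singularity. This is true for non-uniform Fuchsian lattices \cite{GuLJ93}. It is false for dense subgroups \cite{BPS12}, \cite{Bou12}, and so the question is about discrete ones.

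On the solvable side, Kaimanovich \cite{Kai91} identified the Poisson boundary of a polycyclic group with the contracted part of the ambient Lie group, equipped with the measure $\nu$. The type of $\nu$ was studied for the three-dimensional group $\mathrm{Sol}$ by Brieussel and Tanaka \cite{BrTa15}, whose work is the closest to ours. They obtained both absolutely continuous and singular examples from Bernoulli convolutions. For a lattice in $\mathrm{Sol}$, however, the scale is a Pisot unit, and one meets the obstruction of Erd\H{o}s \cite{Erd39}.

We prove that this obstruction disappears in the presence of four or more independent units (Theorem \ref{Thmax+b.2}). For instance, the cocompact lattice
\[
\Z^{5}\rtimes\Z^{4}\subset\R^{5}\rtimes\R^{4}
\]
attached to the field $\mathbb{Q}(\cos\frac{2\pi}{11})$ carries finitely supported generating walks whose Poisson boundary is the real line with the Lebesgue class. To our knowledge, no finitely supported walk on a lattice in a connected Lie group was previously known to have a non-trivial Poisson boundary of Lebesgue type. The examples are stable under small changes of the weights.

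A second motivation is the description of positive harmonic functions. On nilpotent groups the minimal ones are characters \cite{Mar66}. On a class of connected solvable groups, Raugi \cite{Rau96} described them in terms of characters and boundary points. In Chapter \ref{Harm} we obtain the corresponding families of minimal functions on $\Gamma$, for Lebesgue-almost every boundary point.

The number four comes from the fact that the paths of two independent walks with the same nonzero drift on $\Z^{r}$ have a finite expected number of intersections exactly when $r\geq4$. The same threshold governs the second moment method for directed polymers, due to Imbrie and Spencer \cite{ImSp88} and Bolthausen \cite{Bol89}, and we borrow that point of view. Our environment is arithmetic, and the role of independence is taken over by a Diophantine weight. In Chapter \ref{Posi} we show that the threshold cannot be lowered.

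We stress three limits of the results. They do not decide the conjecture of \cite{KaLP11} for semisimple lattices. They do not describe the Martin boundary over the exceptional null set. And for $r\leq3$ we exclude $L^{2}$ densities for positive filters, but we do not prove singularity.

\section{\label{ax+b}The $ax+b$ group of a number field}

Let $K$ be a totally real number field of degree $d=r+1\geq2$. Using its $d$ real embeddings, we view $K$ as a subring of $V=\R^{d}$, with coordinatewise multiplication. We write $x_{v}$ for the coordinates of $x\in V$, and all norms and distances in $V$ refer to $\|x\|=\max_{v}|x_{v}|$.

The ring of integers $\OO$ is a lattice in $V$. Its dual lattice
\[
\Lambda=\{\eta\in V\mid\eta\cdot b\in\Z\text{ for all }b\in\OO\}
\]
is a fractional ideal of $K$, the inverse different. Let $U$ be the group of totally positive units. Then $u\Lambda=\Lambda$ for $u\in U$. By Dirichlet's theorem, $u\mapsto\log u$ maps $U$ isomorphically onto a lattice of rank $r$ in the hyperplane $\sum_{v}x_{v}=0$. Set $|u|=\|\log u\|$.

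The polycyclic group
\[
\Gamma=\OO\rtimes U,\qquad(b,u)(b',u')=(b+ub',uu'),
\]
is a cocompact lattice in the connected group $V\rtimes\R^{r}$, where $\R^{r}$ acts by the positive diagonal matrices of determinant one.

We write a finitely supported probability measure on $\Gamma$ as
\[
\mu(b,u)=\pi(u)\,\kappa_{u}(b),
\]
where $\pi$ is a probability measure on $U$, and the $\kappa_{u}$, for $u$ in the support of $\pi$, are probability measures on $\OO$. We call $\mu$ \emph{generating} if its support generates $\Gamma$ as a semigroup. The \emph{drift} is $\ell=\sum_{u}\pi(u)\log u$, and it is \emph{regular} if $\ell_{v}\neq0$ for all $v$. In that case both sets
\[
I=\{v\mid\ell_{v}<0\},\qquad J=\{v\mid\ell_{v}>0\}
\]
are nonempty. Write $x=x_{I}+x_{J}$ for the corresponding decomposition, and let $E=\R^{I}\subset V$. The element $g=(b,u)$ acts on $E$ by $gx=ux+b_{I}$, with Jacobian $\det g=\prod_{v\in I}u_{v}$.

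Let $(b_{n},u_{n})$, $n\geq1$, be independent with law $\mu$, and set $U_{0}=1$, $U_{n}=u_{1}\cdots u_{n}$. The \emph{harmonic measure} $\nu$ is the law of the almost surely convergent series
\[
\sum_{n\geq1}(U_{n-1}b_{n})_{I}.
\]
It satisfies $\nu=\sum_{s}\mu(s)\,s\nu$. Introduce the $\Lambda$-periodic \emph{filters}
\[
m_{u}(\theta)=\sum_{b\in\OO}\kappa_{u}(b)\,e^{2\pi i\,\theta\cdot b},\qquad\theta\in V.
\]
For $\hat{\nu}(\xi)=\int e^{2\pi i\,\xi\cdot x}\,d\nu(x)$, the stationarity equation becomes
\begin{equation}
\hat{\nu}(\xi)=\sum_{u}\pi(u)\,m_{u}(\xi)\,\hat{\nu}(u\xi),\qquad\xi\in E.\label{eqax+b.1}
\end{equation}

\begin{definition}
\label{Defax+b.1}We say that $\mu$ is \emph{$(\delta,\varepsilon)$-spread} if each of its filters satisfies $|m_{u}(\theta)|\leq\varepsilon$ whenever $\dist(\theta,\Lambda)>\delta$.
\end{definition}

\begin{theorem}
\label{Thmax+b.2}Suppose $r\geq4$. Let $S$ be a finite set which generates $U$ as a semigroup, and let $p>0$. Then there are $\delta,\varepsilon>0$ with the following property. Let $\mu$ be a finitely supported $(\delta,\varepsilon)$-spread probability measure on $\Gamma$ such that $\pi$ has support $S$, and
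\begin{equation}
\min_{u\in S}\pi(u)\geq p,\qquad\min_{v}|\ell_{v}|\geq p.\label{eqax+b.2}
\end{equation}
\begin{enumerate}
\item \label{Thmax+b.2(1)}The harmonic measure $\nu$ has a density $f\in L^{2}(E)$.
\item \label{Thmax+b.2(2)}If $\mu$ is generating, then $f>0$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{example}
\label{Exaax+b.3}Let $\pi$ be any probability measure with support $S$ and regular drift. Let $\omega_{1},\dots,\omega_{d}$ be a $\Z$-basis of $\OO$, and let $\kappa$ give mass $\frac{2}{3}$ to $0$ and mass $\frac{1}{6d}$ to each $\pm\omega_{i}$. The filter $m$ of $\kappa$ takes values in $[\frac{1}{3},1]$, and equals $1$ only on $\Lambda$. The measure
\[
\mu(b,u)=\pi(u)\,\kappa^{\ast N}(b)
\]
is generating, since the semigroup of its support contains $\{0\}\times U$, and therefore all $(\pm\omega_{i},1)$. Its filters all equal $m^{N}$, so the theorem applies for large $N$. By the choice of $S$ and $\pi$, the set $I$ can be made any nonempty proper set of coordinates. If the hypotheses hold with strict inequalities, then they hold for all nearby measures with the same support.
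\end{example}

\section{\label{Proo}Proof of Theorem \ref{Thmax+b.2}}

We will show that $\hat{\nu}\in L^{2}(E)$. As in Erd\H{o}s's work \cite{Erd39}, \cite{Erd40}, we follow the lattice point nearest to the frequency $U_{n}\xi$. The filters give no gain while the frequency stays close to $\Lambda$, and they give a factor $\varepsilon$ each time it is away. The difficulty is to sum over the many places at which it can leave. Four lemmas prepare for this.

In this chapter, $C$ and $c$ denote positive constants which depend only on $K$, $S$ and $p$. In particular, they do not depend on $\varepsilon$. Let
\[
L=\max_{u\in S}e^{|u|},\qquad\lambda_{1}=\min_{\eta\in\Lambda\setminus\{0\}}\|\eta\|.
\]
Fix $\delta\in(0,1)$ with $(L+1)\delta<\lambda_{1}$. Fix $\rho\geq L$ such that every point of $V$ is within distance $\rho$ of $\Lambda$.

Let $G(u)=\sum_{n\geq0}\PP(U_{n}=u)$ be the Green function of $\pi$, and define the cone
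\[
\CC=\Bigl\{u\in U\setminus\{1\}\Bigm|\operatorname{sgn}(\ell_{v})\log u_{v}\geq\frac{p\,|u|}{2\log L}\text{ for all }v\Bigr\}.
\]
The first lemma is the only place where $r\geq4$ is used.

\begin{lemma}
\label{LemProo.1}For each $t\geq0$,
\begin{equation}
\sum_{u\notin\CC}(1+|u|)^{t}\,G(u)\leq C_{t},\label{eqProo.1}
\end{equation}
where $C_{t}$ depends only on $K,S,p,t$. If $r\geq4$, then
\begin{equation}
\sum_{u\in U}(1+|u|)^{1/4}\,G(u)^{2}\leq C.\label{eqProo.2}
\end{equation}
\end{lemma}

\begin{proof}
We always have $|U_{n}|\leq n\log L$. By Hoeffding's inequality, $\|\log U_{n}-n\ell\|\leq pn/2$ outside an event of probability at most $Ce^{-cn}$. For $n\geq1$ this inequality implies that $U_{n}\in\CC$ and $|U_{n}|\geq pn/2$. This proves (\ref{eqProo.1}).

Since $S$ generates $U\cong\Z^{r}$ as a semigroup, it lies in no affine hyperplane of $\Z^{r}$. Hence $\sup_{u}\PP(U_{n}=u)\leq Cn^{-r/2}$; see \cite[\S7]{Spi76}. The constant is uniform in $\pi$, because the bound follows by Fourier inversion from
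\[
|\hat{\pi}(\gamma)|^{2}\leq1-p^{2}\sum_{u,u'\in S}\bigl(1-\operatorname{Re}\gamma(u/u')\bigr),\qquad\gamma\in\widehat{U}.
\]
Now split the $n$ steps into two halves. If $U_{n}=u$, then one half deviates from its mean by at least $\frac{1}{2}\|\log u-n\ell\|$. Applying Hoeffding's inequality to that half, and the preceding bound to the other, we get
\[
\PP(U_{n}=u)\leq Cn^{-r/2}\exp\bigl(-c\|\log u-n\ell\|^{2}/n\bigr).
\]
Let $u\neq1$, and sum over $n\geq|u|/\log L$. The terms with $n\leq2|u|/p$ contribute at most $C|u|^{-r/2}|u|^{1/2}$, and each remaining term is at most $Ce^{-cn}$. Also $G(1)\leq C$. Thus $G(u)\leq C(1+|u|)^{-(r-1)/2}$. For $r\geq4$, the sum in (\ref{eqProo.2}) is then at most
\[
C\sum_{n\geq0}\EE\,(1+|U_{n}|)^{-5/4}\leq C\sum_{n\geq0}\bigl((1+n)^{-5/4}+e^{-cn}\bigr)\leq C.\qedhere
\]
\end{proof}

We now construct the weight. The \emph{height} and the \emph{depth} of $\eta\in\Lambda$ are
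\[
H(\eta)=\log^{+}\|\eta\|,\qquad D(\eta)=\log^{+}\frac{1}{\|\eta_{J}\|},
\]
with $H(0)=0$ and $D(0)=\infty$. Since $\Lambda$ is a fractional ideal, $\prod_{v}|\zeta_{v}|$ is bounded away from zero on $\Lambda\setminus\{0\}$. So there is $C_{0}\geq1$ such that
\begin{equation}
|\zeta_{v}|\geq e^{-C_{0}(1+H(\zeta))}\qquad\text{for all }\zeta\in\Lambda\setminus\{0\}\text{ and all }v.\label{eqProo.3}
\end{equation}
Set $D_{0}=\log(1/\delta)$ and $Q=18C_{0}^{2}+D_{0}$, and fix $A>0$ with $1+2^{d}e^{-A}\leq2^{1/4}$. For $\eta\in\Lambda$ and $j\geq0$, define
\begin{align}
\beta_{j}(\eta)&=\min\Bigl\{1,\;2^{-j}\inf_{\zeta\in\Lambda}\max\bigl(H(\zeta),\,Q2^{j}-D(\eta-\zeta)\bigr)\Bigr\},\label{eqProo.4}\\
W(\eta)&=\exp\Bigl(A\sum_{j\geq0}\beta_{j}(\eta)\Bigr).\label{eqProo.5}
\end{align}
Thus $W$ counts the scales at which $\eta_{J}$ has no good approximation of small height. The choice $\zeta=\eta$ gives $0\leq\beta_{j}(\eta)\leq2^{-j}H(\eta)$. Hence $1\leq W<\infty$ and $W(0)=1$. The choice $\zeta=0$ gives
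\begin{equation}
\beta_{j}(\eta)=0\qquad\text{if }Q2^{j}\leq D(\eta).\label{eqProo.6}
\end{equation}

\begin{lemma}
\label{LemProo.2}Let $\eta,\zeta_{0}\in\Lambda$ and $u\in U$. Set $\eta'=u\eta+\zeta_{0}$ and $t=1+|u|+H(\zeta_{0})$. Then
\[
\beta_{j}(\eta)\leq\beta_{j}(\eta')+\min(1,t2^{-j}),\qquad W(\eta)\leq Ct^{2A}\,W(\eta').
\]
\end{lemma}

\begin{proof}
Given $\zeta'\in\Lambda$, let $\zeta=u^{-1}(\zeta'-\zeta_{0})$. Then $H(\zeta)\leq H(\zeta')+t$. Also $\eta-\zeta=u^{-1}(\eta'-\zeta')$, so $D(\eta-\zeta)\geq D(\eta'-\zeta')-t$. This proves the first inequality. The second follows from $\sum_{j\geq0}\min(1,t2^{-j})\leq\log_{2}t+3$.
\end{proof}

\begin{lemma}
\label{LemProo.3}Let $y\in\Lambda$ with $D(y)\leq D_{0}$, and let $w\in U$. Suppose that $\beta_{j}(y)<1$, $\beta_{j}(wy)<1$, and $|w|\leq6C_{0}2^{j}$. Then $|w|\leq3C_{0}2^{j}$.
\end{lemma}

\begin{proof}
Let $s=2^{j}\geq1$. There are $\zeta,\zeta'\in\Lambda$, both of height less than $s$, with
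\[
D(y-\zeta)>(Q-1)s,\qquad D(wy-\zeta')>(Q-1)s.
\]
Since $Q-1\geq D_{0}$, we have $\zeta\neq0$. Consider
\[
z=w\zeta-\zeta'=(wy-\zeta')-w(y-\zeta)\in\Lambda.
\]
The first expression gives $H(z)\leq(6C_{0}+1)s+1\leq8C_{0}s$. The second gives
\[
\|z_{J}\|\leq2e^{(6C_{0}+1-Q)s}\leq e^{(8C_{0}-Q)s}<e^{-9C_{0}^{2}s}\leq e^{-C_{0}(1+H(z))}.
\]
Therefore $z=0$ by (\ref{eqProo.3}), and $w=\zeta'/\zeta$. By (\ref{eqProo.3}) again, all coordinates of $\zeta$ and $\zeta'$ have modulus in $[e^{-2C_{0}s},e^{s}]$. Hence $|w|\leq3C_{0}s$.
\end{proof}

\begin{lemma}
\label{LemProo.4}Let $\eta\in\Lambda$ and $k\geq0$. Let $Y\subset U$ be such that $D(u\eta)\leq D_{0}$ for all $u\in Y$, and $\log Y$ has diameter at most $3C_{0}2^{k}$. Then
\[
\sum_{u\in Y}\exp\Bigl(-A\sum_{j<k}\beta_{j}(u\eta)\Bigr)\leq C_{1}2^{k/4},
\]
where $C_{1}$ is the number of $w\in U$ with $|w|\leq3C_{0}$.
\end{lemma}

\begin{proof}
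The case $k=0$ is clear. Assume the statement for $k$, and let $\log Y$ have diameter at most $3C_{0}2^{k+1}$. By Lemma \ref{LemProo.3}, the part of $Y$ on which $\beta_{k}(u\eta)<1$ has logarithmic diameter at most $3C_{0}2^{k}$. On the rest of $Y$ we have $\beta_{k}(u\eta)=1$. Bisecting each coordinate, we split this rest into at most $2^{d}$ sets of logarithmic diameter at most $3C_{0}2^{k}$. So the sum for $k+1$ is at most $(1+2^{d}e^{-A})C_{1}2^{k/4}\leq C_{1}2^{(k+1)/4}$.
\end{proof}

Let $a(\xi)=1$ if $\dist(\xi,\Lambda)\leq\delta$, and $a(\xi)=\varepsilon$ otherwise. The right-hand side of (\ref{eqax+b.1}) is dominated by the positive transfer operator
\begin{equation}
(RF)(\xi)=a(\xi)\sum_{u\in S}\pi(u)\,F(u\xi),\qquad\xi\in E.\label{eqProo.7}
\end{equation}

\begin{proposition}
\label{ProProo.5}There is $\varepsilon\in(0,1)$, depending only on $K,S,p$, with the following property. If $F\colon E\rightarrow[0,1]$ is Borel, has bounded support, and satisfies $F(\xi)\leq RF(\xi)$ for $\|\xi\|>\delta$, then $\int_{E}F^{2}\leq C$.
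\end{proposition}

\begin{proof}
For $\eta\in\Lambda$, and with $\sup\varnothing=0$, set
\begin{align*}
\varphi(\eta)&=\sup\{F(\xi)\mid\xi\in E,\ \|\xi-\eta\|\leq\rho,\ \dist(\xi,\Lambda)>\delta\},\\
\psi(\eta)&=\sup\{F(\xi)\mid\xi\in E,\ \|\xi-\eta\|\leq\delta\}.
\end{align*}
Both functions have finite support. We use the norm $\|\varphi\|_{W}^{2}=\sum_{\eta}W(\eta)\varphi(\eta)^{2}$. Since $W\geq1$,
\begin{equation}
\int_{E}F^{2}\leq C\bigl(\|\varphi\|_{W}^{2}+\|\psi\|_{W}^{2}\bigr).\label{eqProo.8}
\end{equation}

\emph{Step 1: Frequencies away from the lattice.} Let $\xi$ be as in the definition of $\varphi(\eta)$. Then $\|\xi\|>\delta$, so $F(\xi)\leq\varepsilon F(u\xi)$ for some $u\in S$. Let $\eta'\in\Lambda$ be nearest to $u\xi$. Then $F(u\xi)\leq(\varphi+\psi)(\eta')$ and $\|\eta'-u\eta\|\leq(L+1)\rho$. Thus
\[
\varphi(\eta)\leq\varepsilon\sum_{u\in S}\ \sum_{\zeta\in\Lambda,\ \|\zeta\|\leq(L+1)\rho}(\varphi+\psi)(u\eta+\zeta).
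\]
Each map $\eta\mapsto u\eta+\zeta$ is a bijection of $\Lambda$. Lemma \ref{LemProo.2} therefore gives
\begin{equation}
\|\varphi\|_{W}\leq C\varepsilon\bigl(\|\varphi\|_{W}+\|\psi\|_{W}\bigr).\label{eqProo.9}
\end{equation}

\emph{Step 2: Frequencies near the lattice.} Let $\eta\neq0$, and let $\xi\in E$ with $\|\xi-\eta\|\leq\delta$. Set
\[
\tau=\min\{n\mid\|U_{n}(\xi-\eta)\|>\delta\}.
\]
The $J$-part of $U_{n}(\xi-\eta)$ is $-(U_{n}\eta)_{J}$. It tends to infinity, so $\tau<\infty$ almost surely. For $n<\tau$ we have $\|U_{n}\xi\|\geq\lambda_{1}-\delta>\delta$. Hence $F(U_{n\wedge\tau}\xi)$ is a bounded submartingale, and
\[
F(\xi)\leq\EE\,F(U_{\tau}\xi).
\]
The distance from $U_{\tau}\xi$ to $U_{\tau}\eta$ lies in $(\delta,L\delta]$. Its distance to any other point of $\Lambda$ is at least $\lambda_{1}-L\delta>\delta$. Consequently $F(U_{\tau}\xi)\leq\varphi(U_{\tau}\eta)$.

An element of $\CC$ contracts the coordinates in $I$. So if $U_{\tau}\in\CC$, the exit occurs through a coordinate in $J$, and $U_{\tau}$ belongs to
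\[
X_{\eta}=\{u\in\CC\mid\delta<\|(u\eta)_{J}\|\leq\rho\}.
\]
Since $\PP(U_{\tau}=u)\leq G(u)$, we obtain $\psi(\eta)\leq\psi_{1}(\eta)+\psi_{2}(\eta)$, where
\[
\psi_{1}(\eta)=\sum_{u\notin\CC}G(u)\varphi(u\eta),\qquad\psi_{2}(\eta)=\sum_{u\in X_{\eta}}G(u)\varphi(u\eta).
\]
We set $\psi_{1}(0)=\psi_{2}(0)=0$. The triangle inequality, Lemma \ref{LemProo.2} and (\ref{eqProo.1}) give
\begin{equation}
\|\psi_{1}\|_{W}\leq C\sum_{u\notin\CC}G(u)(1+|u|)^{A}\,\|\varphi\|_{W}\leq C\|\varphi\|_{W}.\label{eqProo.10}
\end{equation}

\emph{Step 3: Exits inside the cone.} Fix $\eta\neq0$, and choose $k\geq0$ with $2^{k}\leq1+D(\eta)<2^{k+1}$. For $u\in X_{\eta}$ we have $D(u\eta)\leq D_{0}$ and $\|\eta_{J}\|\leq\rho e^{-c|u|}$. Hence $c|u|-\log\rho\leq D(\eta)\leq D_{0}+|u|$, and so
\begin{equation}
c2^{k}\leq1+|u|\leq C2^{k},\qquad u\in X_{\eta}.\label{eqProo.11}
\end{equation}
Put $q(u)=\exp\bigl(-A\sum_{j<k}\beta_{j}(u\eta)\bigr)$. By (\ref{eqProo.11}), $X_{\eta}$ is a union of at most $C$ sets to which Lemma \ref{LemProo.4} applies. Thus
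\begin{equation}
\sum_{u\in X_{\eta}}q(u)\leq C2^{k/4}.\label{eqProo.12}
\end{equation}
By (\ref{eqProo.6}), at most $1+\log_{2}Q$ of the numbers $\beta_{j}(\eta)$ with $j<k$ are nonzero. By Lemma \ref{LemProo.2} and (\ref{eqProo.11}),
\[
\sum_{j\geq k}\beta_{j}(\eta)\leq\sum_{j\geq k}\beta_{j}(u\eta)+C.
\]
Together these two facts yield
\begin{equation}
W(\eta)\leq C\,q(u)\,W(u\eta),\qquad u\in X_{\eta}.\label{eqProo.13}
\end{equation}
The Cauchy--Schwarz inequality and (\ref{eqProo.11})--(\ref{eqProo.13}) now give
\begin{align*}
W(\eta)\psi_{2}(\eta)^{2}&\leq\Bigl(\sum_{u\in X_{\eta}}q(u)\Bigr)\sum_{u\in X_{\eta}}\frac{W(\eta)}{q(u)}\,G(u)^{2}\varphi(u\eta)^{2}\\
&\leq C\sum_{u\in U}(1+|u|)^{1/4}G(u)^{2}\,W(u\eta)\varphi(u\eta)^{2}.
\end{align*}
Summing over $\eta$ and using (\ref{eqProo.2}), we get $\|\psi_{2}\|_{W}\leq C\|\varphi\|_{W}$.

Finally, $W(0)\psi(0)^{2}\leq1$. With (\ref{eqProo.10}), this shows that $\|\psi\|_{W}\leq1+C\|\varphi\|_{W}$. Substitution in (\ref{eqProo.9}) gives $\|\varphi\|_{W}\leq C\varepsilon(1+\|\varphi\|_{W})$. Since $\|\varphi\|_{W}$ is finite, it is at most $1$ when $C\varepsilon\leq\frac{1}{2}$. The proposition follows from (\ref{eqProo.8}).
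\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmax+b.2}]
\emph{Ad} (\ref{Thmax+b.2(1)}): Let $F_{0}$ be the indicator function of $\{\xi\in E\mid\|\xi\|\leq\delta\}$, and let $F_{n}=R^{n}F_{0}$. Iterating (\ref{eqax+b.1}), we find
\[
|\hat{\nu}(\xi)|\leq\EE\prod_{j<n}a(U_{j}\xi)\leq F_{n}(\xi)+\PP(\|U_{n}\xi\|>\delta).
\]
For $\xi\in E$ we have $U_{n}\xi\rightarrow0$ almost surely, so $|\hat{\nu}|\leq\sup_{n}F_{n}$. Each function $\max_{j\leq n}F_{j}$ satisfies the hypotheses of Proposition \ref{ProProo.5}. Monotone convergence gives $\hat{\nu}\in L^{2}(E)$, and Plancherel's theorem gives the density.

\emph{Ad} (\ref{Thmax+b.2(2)}): The group $\OO_{I}=\{b_{I}\mid b\in\OO\}$ is dense in $E$, because its annihilator is $\Lambda\cap E=\{0\}$. Each element $(b,1)$ is charged by some convolution power of $\mu$. By stationarity, there are then constants $c_{b}>0$ such that
\begin{equation}
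f(x)\geq c_{b}\,f(x-b_{I})\qquad\text{for a.e. }x\in E.\label{eqProo.14}
\end{equation}
So $\{f>0\}$ is invariant, up to null sets, under a dense group of translations. It has positive measure, and hence it is conull.
\end{proof}

\section{\label{Harm}Minimal harmonic functions}

Let $\mu$ be generating, and let $\chi\colon U\rightarrow(0,\infty)$ be a character, viewed also as a character of $\Gamma$. Set
\[
\lambda=\sum_{u}\pi(u)\chi(u),\qquad\mu_{\chi}=\lambda^{-1}\chi\mu.
\]
The probability measure $\mu_{\chi}$ has the same filters as $\mu$. So, given a compact set of characters for which the drift of $\mu_{\chi}$ is regular, a single choice of $N$ in Example \ref{Exaax+b.3} makes Theorem \ref{Thmax+b.2} apply to all the measures $\mu_{\chi}$.

\begin{theorem}
\label{ThmHarm.1}Suppose that $\mu_{\chi}$ satisfies the hypotheses of Theorem \ref{Thmax+b.2}, and let $\ell$, $E$, $\nu$ and $f$ be the objects attached to $\mu_{\chi}$.
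\begin{enumerate}
\item \label{ThmHarm.1(1)}The Poisson boundary of $\mu_{\chi}$ is $E$ with the Lebesgue class, and the asymptotic entropy of $\mu_{\chi}$ equals $\frac{1}{2}\sum_{v}|\ell_{v}|$.
\item \label{ThmHarm.1(2)}For Lebesgue-almost every $x\in E$, the function
\[
h_{\chi,x}(g)=\chi(g)\,(\det g)^{-1}f(g^{-1}x)
\]
is a minimal positive solution to $Ph=\lambda h$.
\item \label{ThmHarm.1(3)}The map $\Phi\mapsto\int_{E}\Phi(x)\,h_{\chi,x}\,dx$ is a bijection from $L^{\infty}(E,dx)$ onto the space of solutions to $Ph=\lambda h$ for which $h/\chi$ is bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Ad} (\ref{ThmHarm.1(1)}): That $(E,\nu)$ is the Poisson boundary is due to Kaimanovich \cite{Kai91}. We recover this while computing the entropy. We use the following criterion \cite{KaVe83}: for a step distribution of finite entropy, the Furstenberg entropy of a quotient of the Poisson boundary is at most the asymptotic entropy, with equality only for the Poisson boundary itself. The space $(E,\nu)$ is such a quotient, since $\nu$ is the law of the limit of the images of any point of $E$ under the walk.

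For small $t>0$ we have $\EE\,(u_{1})_{v}^{t}<1$ for all $v\in I$, so $\nu$ has a finite moment of some positive order. With $f\in L^{2}$, this shows that $\log f\in L^{1}(\nu)$. The Furstenberg entropy is therefore
\[
-\sum_{g}\mu_{\chi}(g)\int_{E}\log\frac{(\det g)\,f(gx)}{f(x)}\,d\nu(x)=-\sum_{v\in I}\ell_{v}=\sum_{v\in J}\ell_{v},
\]
where the terms containing $f$ cancel by stationarity.

For the reverse inequality, let $(B_{n},U_{n})$ be the position of the walk, and let $t>0$. With probability tending to one, $|(B_{n})_{v}|\leq\exp(n(\ell_{v}^{+}+t))$ for all $v$. This box contains $O(\exp(n\sum_{v\in J}\ell_{v}+ndt))$ points of $\OO$, and $U_{n}$ takes $O(n^{r})$ values. As the step distribution has finite support, the exceptional event contributes $o(n)$ to the entropy. So the asymptotic entropy is at most $\sum_{v\in J}\ell_{v}$. The criterion and Theorem \ref{Thmax+b.2} now give (\ref{ThmHarm.1(1)}).

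\emph{Ad} (\ref{ThmHarm.1(2)}) and (\ref{ThmHarm.1(3)}): We have $Ph=\lambda h$ if and only if $h/\chi$ is $\mu_{\chi}$-harmonic. Moreover,
\[
h_{\chi,x}(g)=\chi(g)\,f(x)\,\frac{d\,g\nu}{d\nu}(x).
\]
At almost every point of a Poisson boundary this Radon--Nikodym derivative is a minimal harmonic function of $g$, and the Poisson integral identifies $L^{\infty}(\nu)$ with the bounded harmonic functions; see \cite{KaVe83} and \cite[\S24]{Woe00}. Both assertions follow, since $\nu$ is equivalent to Lebesgue measure.
\end{proof}

\begin{remark}
On this open set of measures, the entropy is thus independent of the translation laws $\kappa_{u}$. It attains the upper bound given by counting lattice points.
\end{remark}

\section{\label{Posi}Positive filters and the critical rank}

The next result applies to every measure in Example \ref{Exaax+b.3}, whatever the value of $N$. It shows that Theorem \ref{Thmax+b.2} fails for $r\leq3$. The proof adapts the argument of \cite{Erd39} to a random sequence of scales.

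\begin{theorem}
\label{ThmPosi.1}Let $r\geq1$. Let $\mu$ be finitely supported and generating, with regular drift, and suppose that all its filters are strictly positive on $V$.
\begin{enumerate}
\item \label{ThmPosi.1(1)}If $r\leq3$, then $\nu$ has no density in $L^{2}(E)$.
\item \label{ThmPosi.1(2)}For any $r$, if $\nu$ has a density $f$, then $f$ is essentially unbounded on every nonempty open subset of $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here the constants may depend on $\mu$. The filters are smooth, periodic, positive, and equal to $1$ on $\Lambda$. Hence $m_{u}(\theta)\geq\exp(-C\dist(\theta,\Lambda))$, and (\ref{eqax+b.1}) gives
\begin{equation}
\hat{\nu}(\xi)\geq\EE\exp\Bigl(-C\sum_{j\geq0}\dist(U_{j}\xi,\Lambda)\Bigr),\qquad\xi\in E.\label{eqPosi.1}
\end{equation}
For $B>0$ and $n\geq1$, let $\Omega_{n}$ be the event that $U_{j}\neq U_{n}$ for all $j<n$, that $\|\log U_{n}-n\ell\|\leq B\sqrt{n}$, and that
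\begin{equation}
\sum_{j\geq0}\|(U_{j})_{I}\|+\sum_{j<n}\|(U_{j}/U_{n})_{J}\|+\sum_{j\geq n}\|(U_{j}/U_{n})_{I}\|\leq B.\label{eqPosi.2}
\end{equation}
Reversing the first $n$ steps shows that the first condition holds with probability at least $\PP(U_{j}\neq1\text{ for all }j\geq1)>0$. Each sum in (\ref{eqPosi.2}) is dominated in law by an almost surely convergent series which does not depend on $n$. With Chebyshev's inequality for the second condition, we can therefore fix $B$ so that $\PP(\Omega_{n})\geq c>0$ for all $n$.

Fix $\zeta\in\Lambda\setminus\{0\}$. For $w\in U$, let $\Delta_{w}\subset E$ be the unit cube centered at $(\zeta/w)_{I}$. Let $\xi\in\Delta_{w}$, and suppose that $\Omega_{n}$ occurs with $U_{n}=w$. Compare $U_{j}\xi$ with $U_{j}\zeta/w\in\Lambda$ for $j<n$, and with $0$ for $j\geq n$. By (\ref{eqPosi.2}), the sum in (\ref{eqPosi.1}) is then at most $B(1+\|\zeta\|)$. The events $\Omega_{n}\cap\{U_{n}=w\}$ are disjoint for different $n$, so
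\begin{equation}
\hat{\nu}\geq c\,g(w)\ \text{ on }\Delta_{w},\qquad\text{where }g(w)=\sum_{n\geq1}\PP(\Omega_{n},\ U_{n}=w).\label{eqPosi.3}
\end{equation}

Let $T_{k}$ be the set of $w\in U$ such that $\|\log w-n\ell\|\leq B\sqrt{n}$ for some $n\in[4^{k},2\cdot4^{k})$. The set $\log T_{k}$ is covered by $O(2^{k})$ balls of radius $O(2^{k})$. Hence
\[
\#T_{k}\leq C2^{k(r+1)},\qquad\sum_{w\in T_{k}}g(w)\geq c4^{k}.
\]
For $k\geq k_{0}$, say, the sets $T_{k}$ are disjoint, and their elements satisfy $\|(\zeta/w)_{J}\|\leq\|\zeta\|$. The points $\zeta/w$ are distinct points of $\Lambda$, so the corresponding cubes $\Delta_{w}$ have bounded overlap. From (\ref{eqPosi.3}) and the Cauchy--Schwarz inequality we get
\[
\int_{E}\hat{\nu}\geq c\sum_{k\geq k_{0}}4^{k}=\infty,\qquad\int_{E}\hat{\nu}^{2}\geq c\sum_{k\geq k_{0}}2^{k(3-r)}.
\]
The last series diverges when $r\leq3$, which proves (\ref{ThmPosi.1(1)}).

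If $f$ were essentially bounded near $0$, its integrals against a Gaussian approximate identity would be bounded. Since $\hat{\nu}\geq0$, Parseval's formula and monotone convergence would give $\int_{E}\hat{\nu}<\infty$, a contradiction. So $f$ is essentially unbounded near $0$. By (\ref{eqProo.14}), which uses only stationarity, the same holds near every point of the dense set $\OO_{I}$. This proves (\ref{ThmPosi.1(2)}).
\end{proof}

\end{document}
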